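# Cohomologically hyperbolic Kähler automorphisms: spectral gap, laminarity and equilibrium states

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Thélin and Dinh proved that an automorphism of a compact Kähler manifold with simple action on cohomology has woven main Green currents and a unique measure of maximal entropy. We show that simple action is automatic when one dynamical degree dominates the others. We then strengthen both conclusions. The main Green currents are laminar in every bidegree, and every Hölder potential whose oscillation is below an explicit sharp bound has a unique equilibrium state. We also prove strong positive recurrence.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $k\ge2$, and let $f$ be a holomorphic automorphism. Let $d_j$ be the spectral radius of $f^*$ on $H^{j,j}(X)$. We call $f$ *cohomologically hyperbolic* if one degree $d_p$ is strictly larger than the others. We then put
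$$d=d_p,\qquad \delta=\max(d_{p-1},d_{p+1})=\max_{j\ne p}d_j .$$
The action on cohomology is *simple* if, in addition, $d$ is a simple eigenvalue on $H^*(X,\mathbb C)$ and the only one of its modulus. In that case there are main Green currents $T^+$ and $T^-$, of bidegrees $(p,p)$ and $(k-p,k-p)$, and a Green probability measure $\mu=T^+\wedge T^-$.

### Previous results

The following are known under the assumption of simple action.

- De Thélin–Dinh [DD] proved that $T^\pm$ are woven, that they are laminar when of bidegree $(1,1)$, and that $\mu$ is the unique measure of maximal entropy.
- Luo–Zhou [LZ1] proved that saddle periodic points equidistribute towards $\mu$.
- Bianchi–Boymurodov–Rakhimov [BBR] proved that ergodic measures of entropy greater than $\log\delta_f$ are supported in $\operatorname{supp}T^+\cap\operatorname{supp}T^-$. Here $\delta_f$ is the maximum of $\delta$ and the moduli of the non-leading eigenvalues on $H^{p,p}$. Stronger results are known on surfaces [C].

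Without simple action, Hu [H] proved that $\int f^{n*}\omega^r\wedge\omega^{k-r}=Cd_r^n+O(\eta^n)$ whenever $\sqrt{d_{r-1}d_{r+1}}<\eta<d_r$. This concerns one matrix coefficient of $f^{n*}$ and does not determine the multiplicity of $d_r$. For $r=1$, simplicity of $d_1$ when $d_1^2>d_2$ is due to Truong [T].

For cohomologically hyperbolic maps, Luo–Zhou [LZ2] obtained finiteness of the ergodic measures of maximal entropy, and uniqueness under an additional bound on the number of periodic points. Periodic point counts on projective varieties are the subject of [Pr]. I have not examined that preprint and claim no priority for uniqueness of the measure of maximal entropy in the projective case.

Strong positive recurrence is known for $C^\infty$ diffeomorphisms of real surfaces with positive entropy [BCS2]. In higher dimension it is known under a condition comparing the entropy with exterior growth rates [BLT].

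### New results

**Theorem A.** *Let $f$ be any automorphism and let $1\le r\le k-1$. List the eigenvalues of $f^*$ on $H^{r,r}(X)$ with algebraic multiplicity. Apart from one copy of $d_r$, they all have modulus at most $\sqrt{d_{r-1}d_{r+1}}$. In particular, every cohomologically hyperbolic automorphism has simple action on cohomology.*

The bound is attained by every linear automorphism of a complex torus. By Theorem A, the results of [DD], [LZ1] and [BBR] hold for all cohomologically hyperbolic automorphisms, and $\delta_f=\delta$.

In Theorems B–D we assume only that $f$ is cohomologically hyperbolic.

A current on an open set is *uniformly laminar* if it is locally of the form $\int[V]\,d\lambda(V)$. Here $\lambda$ is a finite positive measure on a compact family of pairwise disjoint holomorphic graphs over a ball, called plaques.

**Theorem B.** *The currents $T^\pm$ are laminar, whatever their bidegrees. Precisely, for every $\varepsilon>0$ there are an open set $\Omega$ and a uniformly laminar current $R$ on $\Omega$ such that*
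$$R\le T^-,\qquad \|T^--R\|<\varepsilon,$$
*and whose plaques are open subsets of Pesin unstable manifolds of $\mu$. The same holds for $T^+$ with stable manifolds.*

An *equilibrium state* of $\phi$ is an invariant probability measure maximizing $h(\nu)+\int\phi\,d\nu$. The supremum of this quantity is the pressure $P(\phi)$.

**Theorem C.**

1. *Every ergodic measure $\nu$ with $h(\nu)>\log\delta$ is homoclinically related to $\mu$, and $\operatorname{supp}\nu\subset\operatorname{supp}\mu$.*
2. *Let $\phi$ be Hölder continuous with $P(\phi)>\max\phi+\log\delta$. This holds in particular if*
$$\max\phi-\min\phi<\log(d/\delta).$$
*Then $\phi$ has exactly one equilibrium state. It is Bernoulli and its support is $\operatorname{supp}\mu$.*

The uniqueness theorem of [DD] is the case $\phi=0$.

Neither strict inequality in (2) can be made non-strict in general. Take a surface automorphism of positive entropy with an attracting fixed point $q$ [M], so that $\delta=1$. Take a smooth $\phi$ supported in the basin of $q$, with $0\le\phi\le\phi(q)=\log d$. The only ergodic measure charging the basin is the Dirac mass at $q$. So this Dirac mass and $\mu$ are both equilibrium states.

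**Theorem D.** *If $\nu_i$ are ergodic and $h(\nu_i)\to\log d$, then the sums of the positive Lyapunov exponents of $\nu_i$ converge to that of $\mu$, and likewise for the negative exponents.*

*Moreover, let $0<\ell<\frac12\log(d/\delta)$ and $\varepsilon,\tau>0$. There are $C$ and $h_0<\log d$ such that every ergodic $\nu$ with $h(\nu)>h_0$ gives mass at least $1-\tau$ to the set of $x$ satisfying*
$$\|Df^n|_{E^s(f^jx)}\|,\ \|Df^{-n}|_{E^u(f^jx)}\|\le Ce^{-\ell n+\varepsilon|j|}\qquad(n\ge0,\ j\in\mathbb Z).$$
*In particular, $f$ is strongly positively recurrent in the sense of [BCS2].*

The main new tools are an inequality for arbitrary closed forms (Proposition 2.1) and a weighted volume estimate for discs (Proposition 5.3). Several ideas are borrowed:

- Hodge-index arguments for spectral gaps appear in [T, H].
- The plaque counting in Section 4 follows the spirit of [BLS].
- The lift to tangent planes is used in [DD].
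- Lemma 6.1 adapts arguments of Gromov [G] and Newhouse [N1].
- Deriving strong positive recurrence from continuity of exponents is an idea of [BCS2].

We write $dd^c=i\partial\bar\partial$ and often omit wedge signs.

## 2. Proof of Theorem A

In this section $p,q\ge1$ are arbitrary with $p+q=k$. The constants implied by $\lesssim$ and $\asymp$ depend only on $k$.

**Proposition 2.1.** *Let $A,B$ be Kähler forms on $X$, and put $v_j=\int A^jB^{k-j}$. Let $\gamma,\gamma'$ be smooth real closed forms of bidegrees $(p,p)$ and $(q,q)$, with pointwise norms $|\gamma|_A\le1$ and $|\gamma'|_B\le1$. If $\int\gamma B^q=0$, then*
$$\Big|\int\gamma\gamma'\Big|\lesssim\sqrt{v_{p-1}v_{p+1}}.$$

*Proof.* The form $A^{p-1}B^q$ is closed and strictly positive. So $v\mapsto dd^cv\wedge A^{p-1}B^q$ is elliptic and self-adjoint, and its kernel consists of the constants because $X$ is connected. Hence there is a real form $\eta=dd^cv$ with $\eta A^{p-1}B^q=\gamma B^q$. Put
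$$u=\frac{\gamma B^q}{A^pB^q},\qquad \gamma_1=\gamma-uA^p,\qquad \zeta=\eta-uA .$$
Then $|u|\lesssim1$, $|\gamma_1|_A\lesssim1$, $\gamma_1B^q=0$ and $\zeta A^{p-1}B^q=0$. Define the functions
$$V_j=\frac{A^jB^{k-j}}{B^k},\qquad N=-\frac{\zeta^2A^{p-1}B^{q-1}}{B^k}.$$
We claim that $N\ge0$ and that, pointwise,
$$|\gamma_1|_B\lesssim\sqrt{V_{p-1}V_{p+1}},\qquad |\zeta A^{p-1}|_B\lesssim\sqrt{NV_{p-1}},\qquad \Big|\frac{\zeta\gamma_1B^{q-1}}{B^k}\Big|\lesssim\sqrt{NV_{p+1}}.\tag{2.1}$$

Assume this for the moment. By Stokes, $\int\eta^2A^{p-1}B^{q-1}=\int\eta\gamma B^{q-1}=0$. Therefore
$$\int NB^k\le2\int u\eta A^pB^{q-1}=-2\int(\zeta+uA)\gamma_1B^{q-1}\lesssim\Big(v_{p+1}\int NB^k\Big)^{1/2}+v_{p+1}.$$
So $\int NB^k\lesssim v_{p+1}$. By Stokes again,
$$\int\gamma\gamma'=\int(\gamma-\eta A^{p-1})\gamma'=\int(\gamma_1-\zeta A^{p-1})\gamma'.$$
The proposition now follows from (2.1) and Cauchy–Schwarz.

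It remains to prove the claim. At a given point, choose a $B$-orthonormal basis in which $A$ is diagonal, with eigenvalues $a_1\ge\dots\ge a_k>0$. Write $a_I=\prod_{i\in I}a_i$. Then $V_j\asymp a_1\cdots a_j$.

*The first estimate.* The coefficients of $\gamma_1$ satisfy $|(\gamma_1)_{I\bar J}|\lesssim\sqrt{a_Ia_J}$. This is $\lesssim\sqrt{V_{p-1}V_{p+1}}$ unless $I=J=\{1,\dots,p\}$. Since $\gamma_1B^q=0$, that remaining coefficient is minus the sum of the other diagonal coefficients. It therefore obeys the same bound.

*A sum of squares.* Let $\sigma_r$ be the elementary symmetric functions of the $a_i$, with superscripts indicating omitted variables. Put $x_i=\zeta_{i\bar i}$ and $y_i=x_i/a_i$. For a positive combinatorial constant $c$,
$$\sum_i\sigma_{p-1}^ix_i=0,\qquad cN=\sum_{i\ne j}\sigma_{p-1}^{ij}\big(|\zeta_{i\bar j}|^2-x_ix_j\big).\tag{2.2}$$
We use the identity
$$\Big(\sum_i\sigma^i_{p-1}x_i\Big)^2-\sigma_{p-1}\sum_{i\ne j}\sigma^{ij}_{p-1}x_ix_j=\sum_{m=0}^{p-1}\frac{\binom{2m}{m}}{m+1}\sum_{I,U}a_I^2a_U\Big[\Big(\sum_{i\in I}y_i\Big)^2+m\sum_{i\in I}y_i^2\Big],\tag{2.3}$$
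where $I,U$ run over disjoint sets with $|I|=p-m$ and $|U|=2m$.

To check it, compare the matrices of the two quadratic forms in $x$. On the left, the $(i,i)$ entry is $(\sigma^i_{p-1})^2$ and the $(i,j)$ entry is
$$a_ia_j\big[(\sigma^{ij}_{p-2})^2-\sigma^{ij}_{p-1}\sigma^{ij}_{p-3}\big].$$
A monomial $a_J^2a_U$ with $J\cap U=\emptyset$, $|J|=r-m$ and $|U|=2m$ occurs $\binom{2m}m$ times in $\sigma_r^2$ and $\binom{2m}{m+1}$ times in $\sigma_{r+1}\sigma_{r-1}$. The difference of these numbers is $\binom{2m}m/(m+1)$. This gives exactly the entries on the right.

By (2.2) and (2.3), the diagonal and off-diagonal parts of $N$ are both nonnegative. Using the terms with $m=0$ for the diagonal part, we get
$$\sigma_{p-1}^{ij}|\zeta_{i\bar j}|^2\lesssim N\quad(i\neq j),\qquad \Big|a_I\sum_{i\in I}y_i\Big|\lesssim\sqrt{NV_{p-1}}\quad(|I|=p).\tag{2.4}$$
The term with $m=1$, $I=\{1,\dots,p-1\}$ and $U=\{p,p+1\}$ gives $|y_i|\lesssim\sqrt{N/V_{p+1}}$ for $i<p$. For $j\ge p$, applying (2.4) to $I=\{1,\dots,p-1,j\}$ then gives
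$$|y_j|\lesssim\sqrt{N/V_{p+1}}+a_j^{-1}\sqrt{N/V_{p-1}}.$$
Since $V_{p+1}\asymp a_pa_{p+1}V_{p-1}$, we conclude that
$$|y_i|\lesssim\sqrt{N/V_{p+1}}\quad(i\le p),\qquad |x_i|\lesssim\sqrt{N/V_{p-1}}\quad(i>p).\tag{2.5}$$

*The second estimate.* Up to constants, the diagonal coefficients of $\zeta A^{p-1}$ are $a_I\sum_{i\in I}y_i$. The other nonzero coefficients are $\zeta_{i\bar j}a_J$, with $|J|=p-1$ and $i,j\notin J$. As $a_J\le\sigma^{ij}_{p-1}\lesssim V_{p-1}$, both kinds are bounded as required by (2.4).

*The third estimate.* The off-diagonal part of $\zeta$ contributes terms bounded by
$$|\zeta_{i\bar j}|\,a_J\sqrt{a_ia_j}\lesssim\sqrt{Na_Ja_ia_j}\lesssim\sqrt{NV_{p+1}}.$$
The diagonal part contributes terms $x_i(\gamma_1)_{I\bar I}$ with $i\notin I$. For $i\le p$, use (2.5) and $a_ia_I\lesssim V_{p+1}$. For $i>p$, use (2.5) and the first estimate. ∎

*Proof of Theorem A.* Apply Proposition 2.1 with $p=r$, $A=f^{n*}\omega$, $B=\omega$ and $\gamma=f^{n*}\gamma_0$, where $\gamma_0,\gamma'$ are $\omega$-harmonic. Note that $|\gamma|_A=|\gamma_0|_\omega\circ f^n$.

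By Poincaré duality, the restriction of $f^{n*}$ to a hyperplane of $H^{r,r}(X,\mathbb R)$, depending on $n$, has norm at most $C\sqrt{v_{r-1}v_{r+1}}$. This bounds the second singular value of $f^{n*}$, so
$$\Big\|{\textstyle\bigwedge^2}f^{n*}\Big\|\le C\|f^{n*}\|\sqrt{v_{r-1}v_{r+1}}.$$
Take $n$-th roots and use $v_j^{1/n}\to d_j$. The product of the two largest moduli of eigenvalues is then at most $d_r\sqrt{d_{r-1}d_{r+1}}$. The number $d_r$ is itself an eigenvalue, by the Perron–Frobenius theorem for the cone of classes of positive closed currents. This proves the first assertion.

The spectral radius on $H^{a,b}$ is at most $\sqrt{d_ad_b}$ [Di], which gives the second assertion. ∎

## 3. Quoted results and notation

From now on $f$ is cohomologically hyperbolic with dominant index $p$, so its action is simple. The same is true of $f^{-1}$, with index $k-p$ and the same $d$ and $\delta$.

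We have $f^*T^+=d\,T^+$ and $f_*T^-=d\,T^-$. Fix a smooth real closed $(p,p)$-form $\alpha$ in the class of $T^+$, so that $\langle T^-,\alpha\rangle=1$. We use the following results.

**(F1)** [DS] The current $T^-$ is the only positive closed current in its class. The measure $\mu$ is mixing and has maximal entropy $\log d$.

**(F2)** [DD, Corollary 4.2] Every locally closed complex submanifold $V$ of dimension $p$ carries a positive Radon measure $m_V=T^+\wedge[V]$ such that
$$d^{-n}f^n_*(\chi[V])\longrightarrow m_V(\chi)\,T^-\qquad(\chi\in C_c(V)).$$
The statement for smooth $\chi\geq 0$ extends to continuous $\chi$ by positivity. It implies $m_{fV}(fE)=d\cdot m_V(E)$.

**(F3)** [DT] An ergodic measure with entropy greater than $\log\delta$ has complex Lyapunov exponents $\ell_1\ge\dots\ge\ell_p>0>\ell_{p+1}\ge\dots\ge\ell_k$. Those of $\mu$ have modulus at least $\frac12\log(d/\delta)$.

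**(F4)** [DD, Proposition 5.1 and Lemma 5.3] For a measurable partition subordinate to the unstable manifolds, the conditional measures of $\mu$ are normalized restrictions of the measures $m_V$. Consequently, if $\mu(G)=1$, there is a ball $D$ in an unstable manifold with $m_D\ne0$ and $m_D(D\setminus G)=0$.

**(F5)** [BCS1, §1.6, §2 and Corollary 3.3] Two ergodic hyperbolic measures are *homoclinically related* if $W^u(x)$ meets $W^s(x')$ transversally for all $x,x'$ in sets of positive measure for the respective measures, and likewise with the measures exchanged. This is an equivalence relation. Each such measure is related to a hyperbolic periodic orbit $\mathcal O$. All measures related to $\mathcal O$ are supported in its homoclinic class $HC(\mathcal O)$.

In any dimension, a Hölder potential has at most one ergodic hyperbolic equilibrium state related to $\mathcal O$. If it exists, its support is $HC(\mathcal O)$. It is then isomorphic to the product of a Bernoulli shift and a cyclic permutation whose order depends only on $\mathcal O$.

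**Tangent lifts.** Let $\pi:Y\to X$ be the bundle of complex $p$-planes in $TX$. It is a compact Kähler manifold, and $f$ induces an automorphism $g$ of $Y$. A $p$-dimensional submanifold $V$ has a *tangent lift* $\hat V=\{(x,T_xV)\}$. For $\nu$ as in (F3), let $\hat\nu$ be its image under $x\mapsto(x,E^u(x))$.

**Pesin theory.** We use standard Pesin theory [BP]. A *Pesin set* is a compact set of regular points on which the local stable and unstable manifolds have uniform size, vary continuously in the $C^1$ topology, and contract uniformly exponentially. Pesin sets have measure arbitrarily close to $1$. Discarding an invariant null set, we assume that $(x,E^u(x))$ is forward and backward Birkhoff generic for $\hat\nu$ at every regular point $x$.

Along a regular orbit, the local unstable manifolds are holomorphic graphs whose size decays at most subexponentially. By Cauchy's estimates, each point of the tangent lift of $W^u(x)$ is exponentially backward asymptotic to $(x,E^u(x))$. Such a point is therefore backward generic for $\hat\nu$.

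The exponents of $\hat\nu$ along the fibres of $\pi$ are $\ell_j-\ell_i<0$ for $i\le p<j$. So $\hat\nu$ is hyperbolic for $g$, and its local unstable manifolds are these tangent lifts.

## 4. Proof of Theorem B

Fix $\varepsilon>0$. Inside a Pesin set of $\mu$, choose finitely many disjoint compact sets $P_i$ of small diameter with $\sum\mu(P_i)>1-\varepsilon$. Choose small disjoint open neighbourhoods $U_i$ of them.

We can arrange that, in a chart, $U_i$ lies relatively compactly over a ball $B_i\subset\mathbb C^p$, and that each $y\in P_i$ lies on a holomorphic graph $V(y)\subset W^u_{loc}(y)$ over $B_i$ which depends continuously on $y$. If two of these graphs meet, they are open in the same unstable manifold, so they coincide by analytic continuation.

Choose $\chi_i\in C_c(U_i)$ with $0\le\chi_i\le1$ and $\chi_i=1$ on $P_i$. By (F2), the function
$$q_i(y)=m_{V(y)}(\chi_i)$$
is a finite pointwise limit of continuous functions. By Lusin's theorem we may shrink the $P_i$ so that each $q_i$ is continuous, while keeping $\sum\mu(P_i)>1-\varepsilon$.

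By (F4) and Birkhoff's theorem, there is an unstable ball $D$ with $m_D\neq0$ such that $m_D$-almost every point visits each $P_i$ with frequency $\mu(P_i)$. Choose a compact set $E\subset D$ and $\chi\in C_c(D)$, with $0\le\chi\le1$ and $\chi=1$ near $E$, such that
$$m_D(E)>(1-\varepsilon)m_D(\chi)>0.$$

Fix $i$. Choose one point $y$ for each distinct plaque $V(y)$ with $y\in P_i\cap f^n(E)$. Let $\lambda_{i,n}$ be $d^{-n}$ times the sum of the Dirac masses at these points.

For large $n$, each $f^{-n}V(y)$ meets $E$ and has uniformly small diameter in the unstable manifold containing $D$. So it lies in $\{\chi=1\}$. As the plaques are disjoint,
$$\int[V(y)]\,d\lambda_{i,n}(y)\le d^{-n}f^n_*(\chi[D]).\tag{4.1}$$
The volumes of the plaques are bounded below, so the masses of the $\lambda_{i,n}$ are bounded. The plaques also cover $P_i\cap f^n(E)$, so
$$\int q_i\,d\lambda_{i,n}\ge m_D(E\cap f^{-n}P_i).\tag{4.2}$$

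Let $\lambda_i$ be a limit point of the Cesàro averages of $\lambda_{i,n}/m_D(\chi)$. Let $R_i$ be the restriction of $\int[V(y)]\,d\lambda_i(y)$ to $U_i$. Passing to the limit in (4.1) and (4.2) gives
$$R_i\le T^-,\qquad \int q_i\,d\lambda_i\ge(1-\varepsilon)\mu(P_i).$$

Put $R=\sum R_i$ on $U=\bigsqcup U_i$. The current $d^{-n}f^n_*R$ is uniformly laminar on $f^n(U)$, has unstable plaques, and is at most $T^-$. By (F2) and Fatou's lemma,
$$\liminf_n\|d^{-n}f^n_*R\|\ge\sum_i\int\lim_n\|d^{-n}f^n_*(\chi_i[V(y)])\|\,d\lambda_i(y)\ge(1-\varepsilon)^2\|T^-\|.$$
This proves the theorem for $T^-$. For $T^+$, apply it to $f^{-1}$. ∎

**Remark.** This implies laminarity as defined in [DD]. Take $R_n$ on $\Omega_n$ as in the theorem, with $\|T^--R_n\|\to0$. Shrink $\Omega_n$ slightly so that $T^-$ does not charge its boundary. Near a point outside $\partial\Omega_1\cup\dots\cup\partial\Omega_n$, the plaques of $R_1,\dots,R_n$ are graphs over a common ball and are pairwise equal or disjoint. Taking the maximum of their transverse measures gives uniformly laminar currents $R_n'$ that increase to $T^-$. With $R_0'=0$, the sum $T^-=\sum(R'_n-R'_{n-1})$ is an integral of plaques, any two of which intersect in an open subset of both.

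## 5. Weighted volumes of discs

We also write $\alpha$ for $\pi^*\alpha$, and put $\alpha_N=d^{-N}g^{N*}\alpha$. For a function $\varphi$ on $Y$, put $\Sigma_n\varphi=\sum_{j<n}\varphi\circ g^j$.

### 5.1. Invariant tangent currents

A $(p,p)$-form $\gamma$ on $X$ defines a function $\hat\gamma(x,E)=\gamma|_E/\omega^p|_E$ on $Y$. Call a positive current $S$ of bidimension $(p,p)$ on $Y$ *tangent* if
$$S\wedge\pi^*\gamma=\hat\gamma\,S\wedge\pi^*\omega^p$$
for all continuous $\gamma$. Weighted currents of integration on tangent lifts have this property. It passes to sums and to weak limits.

**Lemma 5.1.** *Let $S$ be positive, closed and tangent, with $g_*S=d\cdot S$ and $\langle S,\alpha\rangle=1$. For every continuous $\varphi$, the Cesàro averages of $\langle S,\varphi\alpha_N\rangle$ converge to $\hat\mu(\varphi)$.*

*Proof.* By simplicity, the normalization and (F1), we have $\pi_*S=T^-$. Put $\tau=S\wedge\pi^*\omega^p$. Then $\langle T^-,\gamma\rangle=\int\hat\gamma\,d\tau$ for continuous $\gamma$, and hence for bounded Borel $\gamma$.

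By Theorem B, $T^-$ is carried by a $\sigma$-compact union of unstable plaques. On this set let $E^u(x)$ be the tangent space to the plaque. Let $\sigma_x$ be the semipositive $(1,1)$-form given by the squared norm of the orthogonal projection to $E^u(x)^\perp$, and put $\gamma=\sigma\wedge\omega^{p-1}$.

Theorem B gives $\langle T^-,\gamma\rangle=0$, whereas $\hat\gamma(x,E)>0$ for $E\ne E^u(x)$. So $\tau$ is carried by tangent lifts of unstable manifolds. Thus $\tau$-almost every point is backward generic for $\hat\mu$. By invariance,
$$\langle S,\varphi\alpha_N\rangle=\int(\varphi\circ g^{-N})\,\hat\alpha\,d\tau,\qquad\int\hat\alpha\,d\tau=1 .$$
Dominated convergence concludes the proof. ∎

### 5.2. A recursion

By the Leray–Hirsch theorem, $H^*(Y)$ is a free $H^*(X)$-module with a basis of homogeneous polynomials in the Chern classes of the tautological bundle. These classes are $g$-invariant. So $H^{r,r}(Y)$ is equivariantly the sum of $H^{r,r}(X)$ and copies of $H^{j,j}(X)$ with $j<r$.

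By Theorem A, $g^*$ therefore has spectral radius at most $\delta$ on $H^{r,r}(Y)$ for $r<p$, and also on $H^{p,p}(Y,\mathbb R)/\mathbb R\{\alpha\}$.

Fix $\rho\in(\delta,d)$. Choose $\delta_1>\delta$ and $\lambda>1$ with $\lambda^p\delta_1<\rho$. Fix a Kähler form $\kappa$ on $Y$ and put $\kappa_j=g^{j*}\kappa$. For $0\le i_1\le\dots\le i_r$ we have
$$\|\{\kappa_{i_1}\cdots\kappa_{i_r}\}\|\le C\delta_1^{i_r}\tag{5.1}$$
if $r<p$, and the same bound holds modulo $\mathbb R\{\alpha\}$ if $r=p$. This follows by induction on $r$, writing the product as $g^{i_1*}(\kappa\,\kappa_{i_2-i_1}\cdots\kappa_{i_r-i_1})$.

A *disc* $D\subset X$ is the image of the unit ball of $\mathbb C^p$ under a holomorphic embedding defined near the closed ball. We identify $D$ with the ball and with $\hat D$. On $D$ put
$$\chi=(1-|z|^2)^{2p+3},\qquad\beta=-dd^c\log(1-|z|^2),\qquad c_D=m_D(\chi).$$
Thus $c_D>0$ exactly when $m_D\ne0$.

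Let $u_0,u_1,\dots$ be smooth real functions on $Y$ with $\|u_j\|_{C^2}\le t\le1$. We call them weights. Define
$$w_n=\chi\exp\sum_{j<n}u_j\circ g^j,\qquad\Theta_n=\lambda^n\beta+\sum_{j=0}^n\lambda^{n-j}\kappa_j,$$
$$A_n=d^{-n}\int_{\hat D}w_n\Theta_n^p,\qquad b_n=d^{-n}\int_{\hat D}w_n\,g^{n*}\alpha,\qquad\epsilon_n=t+\lambda^{-n}.$$
*All constants below are independent of $D$, $n$, $t$ and the weights.*

The forms $\partial\log\chi$ and $dd^c\log\chi$ are bounded in the metric $\beta$. Since $\Theta_n\ge\lambda^n\beta$ and $\Theta_n\ge\lambda^{n-j}\kappa_j$, summing geometric series gives
$$|\partial w_n|_{\Theta_n}\le C\sqrt{\epsilon_n}\,w_n,\qquad|dd^cw_n|_{\Theta_n}\le C\epsilon_nw_n.\tag{5.2}$$
Also $|g^{n*}\Psi|_{\Theta_n}\le C\|\Psi\|_\infty$ for every form $\Psi$ on $Y$.

Integration by parts produces no boundary terms, because $\beta=O((1-|z|^2)^{-2})$ and $\chi$ vanishes to order $2p+3$. So for a smooth $(r-1,r-1)$-form $\Psi$ on $Y$,
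$$d^{-n}\Big|\int w_n\Theta_n^{p-r}\,g^{n*}dd^c\Psi\Big|\le C\epsilon_n\|\Psi\|_\infty A_n.\tag{5.3}$$

Write $d^{-1}g^*\alpha=\alpha+dd^c\Psi_0$. Using (5.3) and $\Theta_{n+1}\le C\Theta_n$, we get
$$A_{n+1}\le CA_n,\qquad|b_{n+1}-b_n|\le C\epsilon_nA_n.\tag{5.4}$$

For $L\ge1$ we have $\Theta_{n+L}=\lambda^L\Theta_n+g^{n*}\Xi$, where $\Xi=\sum_{j=1}^L\lambda^{L-j}\kappa_j$. By (5.1) and the $\partial\bar\partial$-lemma, for $1\le r\le p$,
$$\Xi^r=H_r+dd^c\Psi_r+c_{r,L}\,\alpha,\qquad\|H_r\|_\infty\le CL^p\lambda^{rL}\delta_1^L,$$
where the last summand occurs only for $r=p$, and $C$ is independent of $L$.

Suppose $t\le1/L$, so that $w_{n+L}\le e\,w_n$. Expanding $\Theta_{n+L}^p$ and using (5.3) gives
$$A_{n+L}\le C_L|b_n|+\big(CL^p(\lambda^p\delta_1/d)^L+C_L\epsilon_n\big)A_n .$$
Fix $L$ so large that $CL^p(\lambda^p\delta_1/d)^L\le\theta:=(\rho/d)^L\le\frac14$. From now on constants may depend on $L$. For some constant $K>0$,
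$$A_{n+L}\le\tfrac K2|b_n|+(\theta+C\epsilon_n)A_n.\tag{5.5}$$

**Lemma 5.2.** *Take all weights equal to zero. If $c_D>0$, then $A_n\le Kb_n$ for all large $n$. If $c_D=0$, then $\limsup A_n^{1/n}\le\rho/d$.*

*Proof.* We may take $t=0$, so $\epsilon_n=\lambda^{-n}$. By (F2), applied on a slightly larger ball, $b_n\to c_D$. By (5.5), $A_n$ is bounded and $\limsup A_n\le\frac23Kc_D$. This proves the first assertion.

If $c_D=0$, put $A_n^*=\sup_{j\ge n}A_j$. Summing (5.4) gives $|b_n|\le C\lambda^{-n}A_n^*$. Then (5.5) gives $A^*_{n+L}\le(\theta+C\lambda^{-n})A_n^*$, which proves the second assertion. ∎

### 5.3. The main estimate

**Proposition 5.3.** *Let $\varphi$ be a smooth real function on $Y$ and let $\eta>0$. There is $t>0$ such that, for every disc $D$ with $c_D>0$, both*
$$\limsup_n\frac1n\log\int\chi e^{t\Sigma_n\varphi}\,dm_D\qquad\text{and}\qquad\limsup_n\frac1n\log\Big(d^{-n}\int_{\hat D}\chi e^{t\Sigma_n\varphi}\Theta_n^p\Big)$$
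*are at most $t(\hat\mu(\varphi)+\eta)$.*

*Proof.* We may assume $\|\varphi\|_{C^2}\le1$. Throughout, $t>0$ is smaller than a constant independent of $D$.

*Step 1: an invariant cone.* Given $D$ and $t$, choose $n_0$ such that $\lambda^{-n_0}\le t$ and the first inequality of Lemma 5.2 holds for $n\ge n_0$. Consider any weights with $u_j=0$ for $j<n_1:=n_0+L$. We claim that
$$0<A_n\le Kb_n,\qquad|b_{n+1}/b_n-1|\le Ct\qquad(n\ge n_0).\tag{5.6}$$
The first assertion holds for $n_0\le n\le n_1$. If it holds for $n$, then (5.4) and (5.5) give
$$A_{n+L}\le(\tfrac34+Ct)Kb_n,\qquad b_{n+L}\ge(1-Ct)b_n.$$
So it holds for $n+L$. The second assertion then follows from (5.4).

Now take $u_j=t\varphi$ for $j\ge n_1$. For $n\ge n_1$ put
$$z_n=\int w_n\,dm_D,\qquad R_n=b_n^{-1}d^{-n}g^n_*(w_n[\hat D]).$$

*Step 2: comparison with $m_D$.* For smooth real $\psi$, (F2) gives
$$\lim_{N\to\infty}b_n\langle R_n,\psi\alpha_N\rangle=\int w_n\,\psi\circ g^n\,dm_D.$$
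We estimate the speed of convergence. Integrating by parts,
$$b_n\langle R_n,\psi(\alpha_{N+1}-\alpha_N)\rangle=d^{-n-N}\int dd^c(w_n\,\psi\circ g^n)\wedge g^{(n+N)*}\Psi_0 .$$
By (5.2) and $\Theta_n\le\lambda^{-N}\Theta_{n+N}$, the modulus of this is at most
$$C\|\psi\|_{C^2}\,\lambda^{-N}d^{-n-N}\int w_n\Theta_{n+N}^p .$$
For $\psi=1$ the bound has an extra factor $t$.

Apply (5.6) to the weights obtained by setting $u_j=0$ for $j\ge n$. For small $t$ it gives
$$d^{-n-N}\int w_n\Theta^p_{n+N}\le K(1+Ct)^Nb_n\le K\lambda^{N/2}b_n.$$
Summing the resulting geometric series, we obtain
$$|z_n/b_n-1|\le Ct,\qquad\Big|\frac1{b_n}\int w_n\,\varphi\circ g^n\,dm_D-\langle R_n,\varphi\alpha_N\rangle\Big|\le C\lambda^{-N/2}.$$
Since $z_{n+1}=\int w_ne^{t\varphi\circ g^n}dm_D$, it follows that for every $N$,
$$\log\frac{z_{n+1}}{z_n}\le t\big(\langle R_n,\varphi\alpha_N\rangle+C\lambda^{-N/2}+Ct\big).\tag{5.7}$$

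*Step 3: passing to the limit.* Put $\Pi(t,D)=\limsup\frac1n\log z_n$. Both quantities in the proposition are at most $\Pi(t,D)$. Indeed, $A_n\le2Kz_n$, and omitting the first $n_1$ weights changes the integrals by a factor bounded independently of $n$.

The currents $R_n$ are positive and tangent, have mass at most $K$, and satisfy $\langle R_n,\alpha\rangle=1$. By (5.2), their boundaries have mass at most $C\sqrt t$. Moreover,
$$d^{-1}g_*R_n=(b_{n+1}/b_n)\,e^{-t\varphi\circ g^{-1}}R_{n+1}.$$

Let $R_{t,D}$ be a limit of Cesàro averages of the $R_n$ along a subsequence realizing $\Pi(t,D)$. It is positive and tangent, with the same normalization and the same bounds on its mass and boundary. Also $d^{-1}g_*R_{t,D}-R_{t,D}$ has mass at most $Ct$. Averaging (5.7) gives, for every $N$,
$$\Pi(t,D)/t\le\langle R_{t,D},\varphi\alpha_N\rangle+C\lambda^{-N/2}+Ct .$$

If the proposition fails, there are $t_i\to0$ and discs $D_i$ with $\Pi(t_i,D_i)>t_i(\hat\mu(\varphi)+\eta)$. A limit point $S$ of the $R_{t_i,D_i}$ satisfies the hypotheses of Lemma 5.1. It also satisfies
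$$\hat\mu(\varphi)+\eta\le\langle S,\varphi\alpha_N\rangle+C\lambda^{-N/2}\qquad\text{for every }N.$$
Averaging over $N$ contradicts that lemma. ∎

**Corollary 5.4.** *For every disc $D$ and $m_D$-almost every $x$, the point $(x,T_xD)$ is forward generic for $\hat\mu$.*

*Proof.* We may assume $c_D>0$. By Proposition 5.3 and Markov's inequality, the set $\{\Sigma_n\varphi>n(\hat\mu(\varphi)+2\eta)\}$ has exponentially small $\chi m_D$-measure. Apply the Borel–Cantelli lemma to rational $\eta>0$ and to $\pm\varphi$, for $\varphi$ in a countable dense family of smooth functions. ∎

## 6. Entropy and the proof of Theorem D

**Lemma 6.1.** *Let $\nu$ be ergodic with $h(\nu)>\log\delta$. There are a Pesin set $P$, a point $x\in\operatorname{supp}(\nu|_P)$ and a disc $D\subset W^u_{loc}(x)$ such that $c_D>0$ and, for every continuous $\psi$ on $Y$,*
$$\liminf_n\frac1n\log\int_{\hat D}\chi e^{\Sigma_n\psi}\Big(\sum_{j<n}\kappa_j\Big)^p\ge h(\nu)+\hat\nu(\psi).\tag{6.1}$$

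*Proof.* Choose a Pesin set $\hat P$ of positive measure for $(g,\hat\nu)$, lying in the $E^u$-lift of a Pesin set $P$ of $\nu$. By Egorov's theorem, we may assume that the empirical measures of points of $\hat P$ converge uniformly to $\hat\nu$. Take $y\in\operatorname{supp}(\hat\nu|_{\hat P})$, put $x=\pi(y)$, and let $D$ be a small unstable disc centred at $x$.

Fix a small $r>0$. Let $P'$ be a sufficiently small neighbourhood of $y$ in $\hat P$. For $y'\in P'$, the manifold $W^s_{loc}(y')$ meets $\hat D\cap\{|z|<1/2\}$ at a point $z(y')$. The forward orbit of $z(y')$ stays within distance $r$ of that of $y'$.

Below, $e(r)$ denotes a quantity tending to $0$ with $r$. By the Brin–Katok theorem [BK], for large $n$ the positive-measure set $P'$ contains an $(n,4r)$-separated set with at least $e^{n(h(\nu)-e(r))}$ points. The corresponding points $z(y')$ have disjoint $(n,r)$-Bowen balls in $\hat D$. On these balls $\chi$ is bounded below and $\Sigma_n\psi\ge n(\hat\nu(\psi)-e(r))$.

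Apply Lelong's inequality to the image of $\hat D$ in $Y^n$ under $(\mathrm{id},g,\dots,g^{n-1})$, as in [G]. Each of these Bowen balls has $(\sum_{j<n}\kappa_j)^p$-volume at least some $c(r)>0$ independent of $n$. Summing over the balls and letting $r\to0$ proves (6.1).

Finally, take $\psi=0$ and apply Lemma 5.2 with $\rho\in(\delta,e^{h(\nu)})$. Since $\Theta_n\ge\sum_{j<n}\kappa_j$, the case $c_D=0$ would give $h(\nu)\le\log\rho$. So $c_D>0$. ∎

*Proof of Theorem D.* Fix one value of $\rho$ in Section 5. Given a smooth $\varphi$ and $\eta>0$, let $t$ be as in Proposition 5.3. By Lemma 6.1, every ergodic $\nu$ with $h(\nu)>\log\delta$ satisfies
$$\hat\nu(\varphi)\le\hat\mu(\varphi)+\eta+\frac{\log d-h(\nu)}t .$$
The number $t$ does not depend on $\nu$. Applying this to $\pm\varphi$ shows that
$$h(\nu_i)\to\log d\quad\Longrightarrow\quad\hat\nu_i\to\hat\mu.\tag{6.2}$$
Using $f^{-1}$, the same holds for the lifts by $E^s$. The sum of the positive exponents is the integral of the continuous function $\log|\det Df|_E|$ against the unstable lift, and similarly for the negative exponents. This proves the first assertion.

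For the second, put $M=\max\|Df^{\pm1}\|$. Choose $\ell<\ell'<\frac12\log(d/\delta)$, and $a>0$ with $-(1-a)\ell'+a\log M\le-\ell$. Fix $\tau'>0$. Let $B_N$ be the set where
$$\|Df^N|_{E^s}\|\ge e^{-\ell'N}\quad\text{or}\quad\|Df^{-N}|_{E^u}\|\ge e^{-\ell'N}.$$
By (F3), $\mu(B_N)\to0$. Each of the two conditions is closed in the corresponding Grassmann bundle. So by (6.2) there are $N$ and $h_0\in(\log\delta,\log d)$ such that $\nu(B_N)<a\tau'$ for every ergodic $\nu$ with $h(\nu)>h_0$.

Apply the maximal ergodic inequality to $f^{N}$ and $f^{-N}$. Outside a set of $\nu$-measure at most $2\tau'$, every initial orbit segment of these two maps spends a proportion at most $a$ of its time in $B_N$. By submultiplicativity, the set
$$\Lambda=\big\{x:\ \|Df^n|_{E^s(x)}\|,\ \|Df^{-n}|_{E^u(x)}\|\le C'e^{-\ell n}\ \text{ for all }n\ge0\big\}$$
has $\nu$-measure at least $1-2\tau'$, where $C'=(Me^{\ell})^N$.

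Choose $b\in(0,1)$ with $2b\log M\le\varepsilon$, and apply the maximal inequality to $f^{\pm1}$. Outside a set of measure at most $4\tau'/b$, each $f^jx$ lies within $b(|j|+1)$ iterates of $\Lambda$. Moving by $m$ iterates changes the constant $C'$ by a factor at most $M^{2m}$. This gives the required bound with $C=C'M^2$. Taking $\tau'=b\tau/4$ completes the proof. ∎

## 7. Proof of Theorem C

**Lemma 7.1.** *Let $D$ be a disc with $c_D>0$. There are a Pesin set $P$ of $\mu$, a point $x'\in\operatorname{supp}(\mu|_P)$ and $n\ge0$ such that $f^n(D)$ meets $W^s_{loc}(x')$ transversally.*

*Proof.* Put $F=f^N$. For $y=(x,E)\in Y$, let $a(y)=\|(DF|_E)^{-1}\|$. Let $c(y)$ be the norm of the map induced by $DF$ on $T_xX/E$. These are positive continuous functions.

As $N\to\infty$, we have $\frac1N\log a\to-\ell_p<0$ and $\frac1N\log c\to\ell_{p+1}<0$, boundedly and $\hat\mu$-almost everywhere. So we can fix $N$ such that
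$$v:=\max(2a,8a^2c)\qquad\text{satisfies}\qquad\int\log v\,d\hat\mu<0 .$$

Fix a small $r_0>0$, depending on $F$. For $Q\ge1$, call a $p$-dimensional submanifold *$Q$-flat at $y=(x,E)$* if it contains the image under $\exp_x$ of the graph of a $C^1$ map
$$\gamma:\{u\in E:|u|<r_0/Q\}\to E^\perp,\qquad\gamma(0)=0,\quad\|D\gamma(u)\|\le Q|u| .$$

*Claim.* There is $M\ge1$ such that $F$ sends a manifold that is $Q$-flat at $y$ to one that is $\max(v(y)Q,M)$-flat at $g^Ny$.

To see this, use exponential charts and write the image of $(u,\gamma(u))$ as $(\Phi(u),\Psi(u))\in DF(E)\oplus DF(E)^\perp$. For a uniform constant $M_0$ and small $r_0$, Taylor's formula gives
$$\|D\Phi-DF|_E\|\le M_0r_0\le\frac1{2a},\qquad\|D\Psi(u)\|\le(cQ+M_0)|u|.$$
So $\Phi$ is injective, its inverse is $2a$-Lipschitz, and its image contains the ball of radius $r_0/(2aQ)$. The new graph $\gamma'=\Psi\circ\Phi^{-1}$ satisfies
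$$\|D\gamma'(u')\|\le4a^2(cQ+M_0)|u'|.$$
The claim follows with $M=\max(1,8M_0\max a^2)$.

By Corollary 5.4, some $y_0\in\hat D$ is generic for $(g,\hat\mu)$. It is also generic for $g^N$. Indeed, any limit of its $g^N$-empirical measures is $g^N$-invariant and at most $N\hat\mu$, and $\hat\mu$ is mixing.

Put $y_j=g^{Nj}y_0$. The disc $D$ is $Q_0$-flat at $y_0$ for some $Q_0\ge M$. Hence $F^j(D)$ is $Q_j$-flat at $y_j$, where $Q_{j+1}=\max(v(y_j)Q_j,M)$. Let $J=\{j\ge1:Q_j=M\}$. Then
$$\log\frac M{Q_0}\le\log\frac{Q_n}{Q_0}\le\sum_{j<n}\log v(y_j)+\|\log v\|_\infty\,\#(J\cap[1,n]).$$
So $J$ has positive lower density.

A limit point of $\frac1n\sum_{j\in J,\,j\le n}\delta_{y_j}$ is therefore a nonzero measure bounded by $\hat\mu$. Its support has positive $\hat\mu$-measure. So it contains a point $y'=(x',E^u(x'))$ with $x'\in\operatorname{supp}(\mu|_P)$ for some Pesin set $P$.

Along a subsequence of $J$ we have $y_j\to y'$, and $F^j(D)$ is $M$-flat at $y_j$. Over a small fixed radius, these flat pieces have slope as small as we wish, and their centres and tangent planes converge to $x'$ and $E^u(x')$. Since $E^u(x')$ is complementary to $T_{x'}W^s_{loc}(x')$, they meet $W^s_{loc}(x')$ transversally for large $j$. ∎

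*Proof of Theorem C.* (1) Let $\nu$ be ergodic with $h(\nu)>\log\delta$. Take $x$ and $D\subset W^u_{loc}(x)$ from Lemma 6.1, and then $x'$ and $n$ from Lemma 7.1.

Transverse intersections persist under $C^1$ perturbation. So $f^nW^u_{loc}(z)$ meets $W^s_{loc}(z')$ transversally for all $z$ near $x$ and $z'$ near $x'$ in the respective Pesin sets. These neighbourhoods have positive $\nu$-measure and positive $\mu$-measure respectively. The same argument for $f^{-1}$ gives the opposite intersections. Hence $\nu$ is homoclinically related to $\mu$.

Let $\mathcal O$ be a periodic orbit related to $\mu$. Applying (F5) to the zero potential gives $\operatorname{supp}\mu=HC(\mathcal O)$. Hence $\operatorname{supp}\nu\subset\operatorname{supp}\mu$. Since $\mu$ is mixing, the cyclic permutation in (F5) is trivial for $\mathcal O$.

(2) The oscillation condition implies the pressure condition, because $P(\phi)\ge\log d+\min\phi$.

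Entropy is upper semicontinuous for $C^\infty$ maps [N2], so an equilibrium state exists. Almost all ergodic components of an equilibrium state are equilibrium states. An ergodic equilibrium state $\nu$ satisfies
$$h(\nu)\ge P(\phi)-\max\phi>\log\delta.$$
So it is hyperbolic by (F3), and related to $\mathcal O$ by part (1). By (F5) it is unique, it is Bernoulli, and its support is $HC(\mathcal O)=\operatorname{supp}\mu$. ∎
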